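\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{introdef}{Definition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\delbar}{\bar{\partial}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Br}{Br}

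\title{Filling-in and the geometric Manin conjecture\\ for almost homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the geometric Manin conjecture for rational curves on smooth projective complex varieties on which a connected linear algebraic group has a dense orbit. Every sufficiently positive integral homology class carries exactly one component of the space of rational curves whose evaluation map is dominant with irreducible general fibre. A sufficiently positive numerical class therefore carries as many such components as the Brauer group has elements. The main tool is the filling-in procedure from the theory of Fock bundles, which recovers a connection from a smooth field. It turns the classification of components into a problem about smooth spheres meeting the boundary positively. For connected stabilizers we obtain irreducibility results in all degrees.
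\end{abstract}

\tableofcontents

\section{Introduction and results}

\subsection{Context}

Let $Y$ be a smooth projective rationally connected variety over $\C$. For $\beta\in H_2(Y,\Z)$, the scheme $\Mor(\PP^1,Y,\beta)$ of rational curves of class $\beta$ may have many irreducible components. Batyrev observed that Manin's conjecture on rational points, read over the function field of $\PP^1$, predicts that most of them are accidental. Lehmann and Tanimoto turned this heuristic into the \emph{geometric Manin conjecture} \cite{LT}; see \cite{Tan} for a survey. One discards the components that come from thin maps to $Y$, that is, from proper subvarieties and from generically finite covers. The conjecture predicts that each sufficiently positive numerical class then carries exactly $|\Br(Y)|$ components.

The discarded components are well understood for Fano varieties \cite{LRT}. The count of the remaining ones has been obtained one family of varieties at a time. Irreducibility is known for homogeneous varieties \cite{Thomsen,KP} and toric varieties \cite{Bourqui}. There are results for del Pezzo surfaces \cite{Testa}, general Fano hypersurfaces \cite{RY} and Fano threefolds \cite{BLRT,BJ}. For equivariant compactifications of vector groups there are motivic asymptotics \cite{CLL,Bilu}. In topology, Segal's theorem on spaces of rational functions \cite{Segal} has been extended to certain varieties on which a solvable group has a free dense orbit \cite{BHM}.

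A variety is \emph{almost homogeneous} if a connected linear algebraic group acts on it with a dense orbit. This class contains the homogeneous, toric and spherical varieties, and the equivariant compactifications of all connected linear groups. It also contains the compactifications of $\mathrm{SL}_n/C$ for finite $C$, which can have non-trivial Brauer group and need not be rational \cite{Bog}. To our knowledge, the conjecture has been open for this class.

\medskip
Our approach comes from a different subject. Kydonakis, Reid and Thomas \cite{KRT} introduced \emph{Fock bundles} to study Hitchin components. In contrast to a Higgs field, a Fock field is a smooth object, constrained pointwise to take values in one adjoint orbit. No holomorphic structure on the bundle is given in advance. A compatible connection is recovered from the field afterwards, by solving an equation which is affine and pointwise in the connection \cite[Proposition 4.2 and Theorem 4.6]{KRT}. They call the resulting construction \emph{filling-in}. Their non-linear flatness equation, which is not always solvable \cite{Cha}, plays no role here.

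We apply the same reversal to maps $s:\PP^1\to Y$. On the dense orbit every tangent vector comes from the Lie algebra $\g$ of the group. So wherever $s$ lies in that orbit, the equation
\[
\delbar s+A\cdot s=0
\]
can be solved for a $\g$-valued $(0,1)$-form $A$, whether or not $s$ is holomorphic. The form $A$ defines a holomorphic principal bundle, and on $\PP^1$ triviality of this bundle fails only along a hypersurface. A hypersurface does not disconnect a complex manifold. This is why smooth homotopies can be converted into algebraic deformations.

Several other ideas are borrowed. Viewing rational curves as an open part of a space of bundles with a section is familiar for flag varieties, and bundles enter the topology of mapping spaces in work of Kirwan \cite{Kirwan} and Gravesen \cite{Gravesen}. Our word combinatorics is that of the Conway--Parker theorem on Hurwitz spaces \cite[Appendix]{FV}, in the form developed in \cite{EVW,Wood}. We apply it to the fundamental rack of Fenn and Rourke \cite{FR}. The existence proof uses combs \cite{GHS} and an argument of Grauert--M\"ulich type.

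\subsection{Results and structure}

Throughout, $Y$ is a smooth connected projective variety of dimension $d\geq1$ over $\C$, and $G$ is a connected linear algebraic group acting on $Y$ with a dense orbit $O=G\cdot o$. We write $C$ for the stabilizer of $o$, and $D_1,\dots,D_k$ for the prime divisors contained in $Y\setminus O$. We do not assume that $Y$ is Fano, that $G$ is reductive, or that there are finitely many orbits. A curve class is \emph{nef} if it has non-negative intersection with every effective divisor.

\begin{introdef}
An irreducible component of $\Mor(\PP^1,Y,\beta)$ is \emph{dominant} if the evaluation map $f\mapsto f(\infty)$ is dominant on it. It is a \emph{Manin component} if, in addition, the general fibre of this map is irreducible.
\end{introdef}

In \cite{LT}, the components to be discarded are specified by numerical invariants of thin maps. We do not use those invariants. For the classes in Theorem \ref{A}, our Manin components are exactly the components that come from no thin map at all (Proposition \ref{prop:manin}). It is in this form that we prove the conjecture.

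\begin{introthm}[Theorem \ref{thm:main}]\label{A}
There is a class $\beta_0$ with the following property. For every $\beta\in H_2(Y,\Z)$ such that $\beta-\beta_0$ is nef, $\Mor(\PP^1,Y,\beta)$ has exactly one Manin component. The numerical class of $\beta$ carries exactly $|\Br(Y)|$ Manin components.
\end{introthm}

Section \ref{sec:filling} contains the filling-in argument. Call a smooth map $S^2\to Y$ a \emph{positive sphere} if it meets $Y\setminus O$ only at smooth points of codimension one, transversally and with positive sign. A general member of a dominant component is a positive sphere.

\begin{introthm}[Theorem \ref{thm:filling}]
Two holomorphic positive spheres lie in the same component of $\Mor(\PP^1,Y)$ if and only if they are homotopic through positive spheres.
\end{introthm}

In Section \ref{sec:spheres} we classify positive spheres. This gives the uniqueness in Theorem \ref{A} under a weaker hypothesis.

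\begin{introthm}[Corollary \ref{cor:unique}]
There is an integer $N$ such that a class with $\beta\cdot D_i\geq N$ for all $i$ carries at most one Manin component.
\end{introthm}

When the stabilizer is connected, no largeness assumption is needed.

\begin{introthm}[Theorem \ref{thm:connected}]
Suppose that $C$ is connected. A class with $\beta\cdot D_i>0$ for all $i$ carries at most one dominant component. If $\pi_2(O)=0$, for instance if $Y$ is an equivariant compactification of $G$, this holds for every class.
\end{introthm}

Existence is proved in Section \ref{sec:existence}. Filling in a positive sphere gives a section of a possibly non-trivial $Y$-bundle. We show that nefness bounds the instability of this bundle after a general deformation, and then remove the remaining instability with a fixed number of free curves. The constants $N$ and $\beta_0$ come from a Noetherian argument and are not effective.

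\section{Preliminaries}

We recall the topology of the dense orbit and some standard facts about free curves. We then characterize Manin components by their monodromy.

\subsection{The dense orbit}

Put $\pi=\pi_1(O,o)$ and $\Gamma=\pi_0(C)$, a finite group. Since $\pi_2(G)=0$, there is an exact sequence
\begin{equation}\label{eq:les}
0\to\pi_2(O)\to\pi_1(C)\to\pi_1(G)\to\pi\to\Gamma\to1.
\end{equation}
In particular $\pi_2(O)$ is finitely generated. The image $Z$ of $\pi_1(G)$ in $\pi$ is central and of finite index. By Schur's theorem, $[\pi,\pi]$ is finite.

Let $D_i^\circ$ be the set of points of $D_i$ at which $Y\setminus O$ is smooth. It is a connected $G$-stable manifold. Put $D=\bigsqcup_i D_i^\circ$ and $Y^\circ=O\cup D$. The variety $Y$ is unirational, hence rationally connected and simply connected. The complement of $Y^\circ$ has complex codimension at least two, so
\[
\pi_1(Y^\circ)=1,\qquad \pi_2(Y^\circ)=H_2(Y^\circ,\Z)=H_2(Y,\Z).
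\]
It follows that $\pi$ is generated by \emph{meridians}, the loops that run along a path in $O$, once positively around $D$, and back.

\subsection{Free curves}

If $f:\PP^1\to Y$ meets $O$, then $\g$ generates $f^*TY$ at the general point. So $f$ is free, and $\Mor(\PP^1,Y)$ is smooth at $f$. Components are $G$-stable. Thus the dominant components correspond to the connected components of the manifold of curves meeting $O$.

A general member of a dominant component avoids any given subvariety of codimension at least two \cite[II.3.7]{Kollar}. By generic smoothness it is transverse to any given reduced divisor. We call $f$ \emph{transverse} if it lies in $Y^\circ$ and is transverse to $D$. The transverse members of a dominant component form a connected dense open subset.

We use the following standard form of the smoothing of combs.

\begin{lemma}[{\cite[Section 2]{GHS}}]\label{lem:comb}
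Let $\mathcal Y\to\PP^1$ be a smooth projective fibration with fibres of dimension $d$. Let $\sigma$ be a section whose normal bundle $\nu$ is a sum of line bundles of degree at least $-b$, where $b\geq0$. Attach to $\sigma$, at $db$ general points and in general directions, immersed free rational curves lying in the fibres. Then the resulting nodal curve deforms to a section whose normal bundle has vanishing $H^1$.
\end{lemma}

The number $db$ bounds $h^1(\nu(-1))$. Each attached curve enlarges the normal bundle along $\sigma$ by an elementary modification, which lowers this dimension until it is zero. The normal bundle of the comb is then globally generated with vanishing $H^1$.

\subsection{Monodromy}

Let $s:S^2\to Y$ be a map with $s^{-1}(Y\setminus O)$ finite. Its \emph{monodromy group} $\Gamma_s$ is the image of
\[
\pi_1(s^{-1}(O))\to\pi\to\Gamma .
\]
It is defined up to conjugacy, and is well defined if $s(\infty)=o$. We call $s$ \emph{full} if $\Gamma_s=\Gamma$. Fullness is witnessed by finitely many loops, so it persists under $C^0$-small deformations among such maps. All transverse members of a dominant component have conjugate monodromy groups.

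\begin{proposition}\label{prop:manin}
For a dominant component $W$ of class $\beta$, consider the conditions:
\begin{enumerate}
\item[(a)] $W$ is a Manin component;
\item[(b)] the transverse members of $W$ are full;
\item[(c)] for every irreducible projective $Y'$ and every generically finite $Y'\to Y$ of degree greater than one, the general member of $W$ does not lift to $Y'$.
\end{enumerate}
Then (c) implies (b), and (b) implies (a). If $\beta\cdot D_i>0$ for all $i$, then (a) implies (b). If $\beta$ is positive on all non-zero effective divisors, then (a) implies (c).
\end{proposition}

\begin{proof}
Let $f\in W$ be transverse with $f(\infty)=o$, and let $C'\subset C$ be the preimage of $\Gamma_f$. Then $f$ lifts to the normalization of $Y$ in $G/C'$, a cover of degree $[\Gamma:\Gamma_f]$. So (c) implies (b).

Let $W_o$ be the fibre of the evaluation map over $o$. The part of $W$ lying over $O$ is $G\times_CW_o$. Hence $\Gamma$ permutes the components of $W_o$ transitively. Given a loop $z(t)$ in $f^{-1}(O)$ based at $\infty$, choose paths $m_t\in\mathrm{PGL}_2(\C)$ and $g_t\in G$ starting at the identity, with $m_t(\infty)=z(t)$ and $g_to=f(z(t))$. The curves $g_t^{-1}fm_t$ form a path in $W_o$. The element $m_1$ lies in the connected stabilizer of $\infty$, and $g_1\in C$ represents the monodromy of the loop. So $\Gamma_f$ preserves the component of $f$ in $W_o$, and (b) implies (a).

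Now assume (a). Let $U\subset O$ be a non-empty Zariski open set such that $\beta$ is positive on every prime divisor in $Y\setminus U$. Let $W_U\subset W$ consist of the curves with $f(\infty)\in U$ that meet $Y\setminus U$ transversally at smooth points of codimension one. The punctured curves $f^{-1}(U)$ form a fibre bundle over $W_U$ with the section $\infty$. So the image of $\pi_1(f^{-1}(U))$ in $\pi_1(U)$ is normalized by the image of $\pi_1(W_U)$. The latter is all of $\pi_1(U)$, because the evaluation map is dominant with irreducible general fibre.

The image of $\pi_1(f^{-1}(U))$ is therefore a normal subgroup containing a meridian of every divisor in $Y\setminus U$. As $Y$ is simply connected, it equals $\pi_1(U)$. Taking $U=O$ gives (b). Taking for $U$ an open set over which $Y'\to Y$ is finite \'etale gives (c).
\end{proof}

\section{Connections associated to positive spheres}\label{sec:filling}

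In this section we enlarge the space of rational curves by allowing a connection. We then show that the connection can be filled in along any homotopy of positive spheres.

\begin{definition}
A \emph{positive sphere} is a $C^1$ map $s:S^2\to Y^\circ$ that is transverse to $D$ and all of whose intersections with $D$ are positive. A \emph{positive homotopy} is a path of positive spheres.
\end{definition}

Positivity is open in the $C^1$ topology, so positive spheres and homotopies may be taken smooth. The class and the monodromy group, up to conjugacy, are invariant under positive homotopy.

\subsection{The space of pairs}

Fix $p>2$, and let $\mathcal A$ be the space of $\g$-valued $(0,1)$-forms on $\PP^1$ of Sobolev class $W^{1,p}$. Each $A\in\mathcal A$ defines a holomorphic structure $E_A$ on the trivial smooth $G$-bundle. Let $\cP$ be the set of pairs $(A,s)$, where $s:\PP^1\to Y$ is of class $W^{2,p}$, meets $O$, and satisfies
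\begin{equation}\label{eq:pair}
\delbar s+A\cdot s=0.
\end{equation}
Here the dot denotes the infinitesimal action of $\g$. The equation says that $s$ is a holomorphic section of $E_A\times_GY$. In particular $s^{-1}(Y\setminus O)$ is finite.

We write $\g_A$ for the adjoint bundle of $E_A$, and $T_s$ for $s^*TY$ with its induced holomorphic structure. The action gives a holomorphic map $\g_A\to T_s$, which is surjective over $s^{-1}(O)$. Let $K$ be the canonical bundle of $\PP^1$.

\begin{lemma}\label{lem:smooth}
The set $\cP$ is a complex Banach manifold.
\begin{enumerate}
\item A form $\alpha\in\mathcal A$ is the first component of a tangent vector at $(A,s)$ if and only if its class lies in the kernel of $H^1(\g_A)\to H^1(T_s)$.
\item The pairs for which $s$ avoids a given subvariety of codimension at least two are dense.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps of class $W^{2,p}$ form a complex Banach manifold, with charts given by fibrewise holomorphic tubular neighbourhoods of graphs; compare \cite{Lempert}. In these charts \eqref{eq:pair} is a holomorphic equation. Its linearization is
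\[
(\alpha,\xi)\longmapsto \delbar_A\xi+\alpha\cdot s .
\]
We claim that it is surjective, even if we require $\xi(z)=0$ at a given point $z$. It has closed image of finite codimension. By Serre duality, a functional vanishing on the image is a holomorphic section of $T_s^*\otimes K(z)$ that annihilates $\g\cdot s$. Such a section vanishes over $s^{-1}(O)\setminus\{z\}$, hence everywhere.

So $\cP$ is a complex manifold, and (1) describes the kernel of the linearization. The claim also shows that evaluation at any point is a submersion $\cP\to Y$. Through any given pair there is thus a finite-dimensional submanifold $V$ for which $V\times\PP^1\to Y$ is a submersion. The preimage of the subvariety has real codimension at least four, so its projection to $V$ has measure zero.
\end{proof}

\begin{lemma}\label{lem:theta}
The set $\Theta\subset\mathcal A$ of forms for which $E_A$ is holomorphically non-trivial is locally the zero set of a holomorphic function, and its complement is dense.
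\end{lemma}

\begin{proof}
Choose a faithful representation $V$ of $G$. The associated bundle $V_A$ has degree zero. It is therefore trivial if and only if the operator $\delbar_A$ on $V_A(-1)$ is invertible. This operator is Fredholm of index zero and affine in $A$, so the condition is locally the non-vanishing of a determinant. It holds at $A=0$, hence on a dense set.

It remains to see that $E_A$ is trivial when $V_A$ is. In that case $E_A$ is given by a holomorphic map $\PP^1\to\mathrm{GL}(V)/G$. By Chevalley's theorem, the target has an ample line bundle associated to a character of $G$. Its pull-back has degree zero, since $E_A$ is topologically trivial. So the map is constant.
\end{proof}

For $A\notin\Theta$ there is a unique gauge transformation $g_A:\PP^1\to G$ that carries $A$ to $0$ and satisfies $g_A(\infty)=1$. It depends continuously on $A$, by the inverse function theorem and the vanishing of $H^0$ and $H^1$ of $\cO(-1)$. If $(A,s)\in\cP$, then $g_A\cdot s$ is a holomorphic curve meeting $O$. It has the same monodromy as $s$. It also has the same class, because $\pi_2(G)=0$.

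\subsection{Filling-in}

\begin{theorem}\label{thm:filling}
\begin{enumerate}
\item Every positive sphere is positively homotopic to a positive sphere $s$ for which there is a pair $(A,s)\in\cP$.
\item Two transverse holomorphic curves lie in the same component of $\Mor(\PP^1,Y)$ if and only if they are positively homotopic.
\end{enumerate}
\end{theorem}

The proof has three steps. We make the spheres holomorphic near $D$, fill in the connection elsewhere, and then move off $\Theta$.

\begin{proof}
\emph{Step 1.} Let $s$ be a smooth positive sphere meeting $D$ at $z=0$ in a local coordinate. Take a holomorphic chart of $Y$ in which $D=\{w_1=0\}$. Let $\ell$ be the complex affine map with $\ell(0)=s(0)$ whose derivative is the complex linear part of $ds(0)$. Replace $s$ by
\[
s+\chi(|z|/\varepsilon)(\ell-s),
\]
where $\chi$ is a cut-off function equal to $1$ near $0$. The $w_1$-component of the new map has the form
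\begin{equation}\label{eq:normal}
az+\theta(z)\,b\bar z+O(|z|^2),\qquad 0\leq\theta\leq1,
\end{equation}
uniformly in $\varepsilon$. Positivity means $|a|>|b|$. So for small $\varepsilon$ no new intersection with $D$ appears, either for the new map or along the linear homotopy to it. The new map is holomorphic near $0$. We do this at every point of $s^{-1}(D)$.

Now let $s_t$ be a positive homotopy between transverse holomorphic curves. The intersection points move smoothly with $t$. Subdivide the time interval so that on each piece they stay in fixed charts, and apply the construction with one small $\varepsilon$. At a subdivision time we obtain two modifications of the same map. Both are holomorphic near the intersection points, and they have the same $1$-jets there. Their linear interpolation in either chart is again holomorphic near these points and of the form \eqref{eq:normal}. The same applies at the two ends, where one of the maps is unmodified. So we may assume that each $s_t$ is holomorphic near $s_t^{-1}(D)$, locally uniformly in $t$.

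\emph{Step 2.} Choose a smooth complex linear right inverse $r$ of the surjection $O\times\g\to TO$. For a map as in Step 1, put
\[
A=-r(\delbar s)\quad\text{on }s^{-1}(O).
\]
This form vanishes near $s^{-1}(D)$, so it extends smoothly by zero, and $(A,s)\in\cP$. This proves (1). The form $A$ depends continuously on $t$ along the homotopy, and it is zero when $s$ is holomorphic. So positively homotopic transverse curves $f_0,f_1$ give points $(0,f_0)$ and $(0,f_1)$ in the same connected component $\cP'$ of $\cP$.

\emph{Step 3.} By Lemmas \ref{lem:smooth} and \ref{lem:theta}, the pairs with $A\in\Theta$ form an analytic subset of the connected complex manifold $\cP'$. It does not contain $(0,f_0)$, so its complement is connected. Choose a path $(A_t,s_t)$ from $(0,f_0)$ to $(0,f_1)$ in this complement. Then $g_{A_t}\cdot s_t$ is a path of holomorphic curves meeting $O$, from $f_0$ to $f_1$. So these curves lie in the same component.

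The converse holds because the transverse members of a component form a connected set.
\end{proof}

\section{Classification of positive spheres}\label{sec:spheres}

This section is topological. We organize positive spheres into a commutative monoid. We show that the homology class is a complete invariant after stabilization, and then that stabilization is unnecessary in large degree.

\subsection{Two monoids}

A positive sphere is \emph{based} if it equals $o$ near $\infty$. Every positive sphere is positively homotopic to a based one. Let $\cS$ be the set of based positive homotopy classes. Juxtaposition makes $\cS$ a commutative monoid, since the usual proof for $\pi_2$ only moves pieces of the domain around. The spheres missing $D$ form the subgroup $\pi_2(O)$, and $\pi$ acts on $\cS$ by change of base point. We write $[s]\in H_2(Y,\Z)$ for the class of $s$, and $n_i(s)=[s]\cdot D_i$.

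A \emph{positive disc} is a map from a disc to $Y^\circ$ that sends the boundary into $O$ and meets $D$ transversally and positively. Consider positive discs defined on the square and equal to $o$ near the top and the two vertical sides. Let $\cM$ be the set of their homotopy classes through maps of the same kind. It is a monoid under horizontal juxtaposition, with an action of $\pi$. The bottom side defines an equivariant homomorphism $\partial:\cM\to\pi$. This is the definition of $\pi_2(Y^\circ,O)$, with positivity imposed.

Let $R_i\subset\cM$ be the set of classes with exactly one intersection point, lying on $D_i^\circ$. We call the elements of $R=\bigsqcup_iR_i$ \emph{letters}.

\begin{lemma}\label{lem:monoids}
\begin{enumerate}
\item The letters generate $\cM$ and satisfy $xy=(\partial x\cdot y)\,x$.
\item The group $\pi$ acts transitively on each $R_i$, through its quotient $\Gamma$. In particular $R$ is finite. The elements $\partial x$, for $x\in R$, generate $\pi$.
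\item The natural homomorphism $\cS\to\cM$ has image $\partial^{-1}(1)$. Two elements with the same image differ by an element of $\pi_2(O)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Join the intersection points to the top side by disjoint arcs. Push the bottom side up onto a neighbourhood of these arcs and the other three sides. This writes the disc as a product of letters. The relation is the usual braid move, which exchanges two points by an isotopy of the domain.

(2) A letter is a small disc transverse to $D_i^\circ$, together with a path in $O$ from $o$ to its boundary. Since $D_i^\circ$ is connected, any two letters in $R_i$ differ by a change of path. If $g_t$ is a loop in $G$, then $g_t\cdot x$ is a homotopy of positive discs that drags the base point along $g_t\cdot o$. So $Z$ acts trivially. The elements $\partial x$ are exactly the meridians.

(3) A disc whose bottom loop is trivial can be closed up by a null-homotopy in $O$. During a homotopy in $\cM$ between two spheres, the bottom side sweeps out a sphere in $O$, which is their difference.
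\end{proof}

For $w\in\cM$, let $\Gamma_w$ be the image in $\Gamma$ of the fundamental group of $w^{-1}(O)$. It is generated by the images of the elements $\partial x$, where $x$ runs over the letters of any factorization of $w$. For spheres it is the monodromy group. Put $m=|\Gamma|$. The next lemma is the Conway--Parker argument.

\begin{lemma}\label{lem:CP}
\begin{enumerate}
\item For each letter $x$, the element $x^m$ is central in $\cM$. Moreover $x^mw=(\gamma\cdot x)^mw$ for all $w\in\cM$ and $\gamma\in\Gamma_w$.
\item If $w$ has more than $m|R_i|$ letters in $R_i$, then $w=x^mw'$ with $x\in R_i$ and $\Gamma_{w'}=\Gamma_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The element $(\partial x)^m$ acts trivially on $R$, so $x^m$ commutes with every letter. If $w=w_1yw_2$, then
\[
x^mw=w_1\,y\,x^m\,w_2=w_1\,(\partial y\cdot x)^m\,y\,w_2=(\partial y\cdot x)^mw .
\]
Iterating gives the claim, since $\Gamma_w$ is finite and generated by the $\partial y$.

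(2) Some $x\in R_i$ occurs at least $m+1$ times. Move the first $m$ occurrences to the front, using $yx=x\,((\partial x)^{-1}\cdot y)$. The remaining word still contains $x$, so it has the same group.
\end{proof}

\subsection{A stabilizing sphere}

\begin{proposition}\label{prop:u}
There is a full element $u\in\cS$ with the following properties.
\begin{enumerate}
\item For every $v\in\cS$ there are $v'\in\cS$ and $j\geq0$ with $v+v'=ju$.
\item If $s$ is full and $n_i(s)\geq j\,n_i(u)+m|R|$ for all $i$, then $s=ju+s'$ with $s'$ full.
\item We have $g\cdot v+u=v+u$ for all $g\in\pi$ and $v\in\cS$.
\item There is $j_0$ such that, for all $a,b\in\cS$ and all $j$, the equality $a+ju=b+ju$ implies $a+j_0u=b+j_0u$.
\end{enumerate}
\end{proposition}

\begin{proof}
A general complete intersection curve lies in $Y^\circ$ and meets each $D_i^\circ$ transversally in $a_i>0$ points. So the meridians $\mu_i$ satisfy $\sum a_i\mu_i=0$ in $H_1(O,\Z)$. Choose integers $b_i>0$ with $b_i|R_i|$ proportional to $a_i$, and put
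\[
\bar u=\prod_i\prod_{x\in R_i}x^{mb_i}\in\cM .
\]
Then $\partial\bar u$ lies in the finite group $[\pi,\pi]$. After multiplying all the $b_i$ by a common factor, we have $\partial\bar u=1$. Let $u\in\cS$ be a lift of $\bar u$. It is full because it contains every letter.

(1) Let $x_1\cdots x_j$ be the image of $v$ in $\cM$. Multiplying on the right by $x_j^{m-1}\cdots x_1^{m-1}$ gives $\prod x_l^m$, which divides $\bar u^j$. So $\bar u^j=x_1\cdots x_j\,w$ for some $w$, and necessarily $\partial w=1$. Lift $w$ to $\cS$ and correct the lift by an element of $\pi_2(O)$, using Lemma \ref{lem:monoids}(3).

(2) By Lemma \ref{lem:CP}(2), we can split off a factor $x^m$ with $x\in R_i$ and leave a full remainder. By Lemma \ref{lem:CP}(1) and transitivity, we can replace $x$ by any element of $R_i$. The bound on $n_i(s)$ lets us repeat this until $\bar u^j$ has been split off. We lift the remainder as in (1).

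(3) The sum $u+v$ is obtained by attaching $v$ at a point of $u^{-1}(O)$. Moving this point around a loop in $u^{-1}(O)$ is a positive homotopy, and it acts on $v$ by the image of the loop in $\pi$. These images contain every $\partial x$, so they exhaust $\pi$.

(4) We first show that $\cS$ is finitely generated. By Lemma \ref{lem:CP}(2), each element of $\cM$ has the form $\prod_xx^{me_x}\,w_0$, where $e\in\mathbb N^R$ and $w_0$ belongs to the finite set of words of length at most $m|R|$. Let $L$ be the kernel of the homomorphism
\[
\Z^R\to Z,\qquad e\mapsto\prod_x(\partial x)^{me_x}.
\]
For fixed $w_0$, the condition $\partial=1$ is either never satisfied or says that $e$ lies in a coset of $L$. By Dickson's lemma, the monoid $L\cap\mathbb N^R$ is finitely generated, and the solutions $e$ form finitely many translates of it. So $\partial^{-1}(1)$ is finitely generated. The same holds for $\cS$, by Lemma \ref{lem:monoids}(3) and \eqref{eq:les}.

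The monoid algebra $\mathbb Q[\cS]$ is therefore Noetherian. The annihilators of the monomials corresponding to $ju$ form an increasing chain of ideals. We take for $j_0$ an index at which this chain stabilizes.
\end{proof}

\subsection{Removing negative intersections}

\begin{proposition}\label{prop:stable}
\begin{enumerate}
\item If $s,s'\in\cS$ and $[s]=[s']$, then $s+ju=s'+ju$ for some $j$.
\item Every class in $H_2(Y,\Z)$ has the form $[s]-j[u]$ with $s$ full.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that a sphere in $Y^\circ$ meets $D$ transversally at a negative point. Let $\delta$ be its restriction to a small disc around that point. The boundary of $\delta$ is the inverse of a meridian. Since $\bar u$ can be written with any given first letter and $\partial\bar u=1$, such an inverse is a product of meridians. So there is a positive disc $F$ with the same oriented boundary as $\delta$. The sphere $v=F\cup(-\delta)$ is positive, and replacing $\delta$ by $F$ adds $[v]$ to the homology class.

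For (2), represent $\beta$ by a sphere transverse to $D$ and make this replacement at each negative point. We obtain an element of $\cS$ of class $\beta+\sum[v_a]$. Complete $\sum v_a$ to a multiple of $u$ by Proposition \ref{prop:u}(1), and add one more copy of $u$ to ensure fullness.

For (1), recall that $\pi_2(Y^\circ)=H_2(Y,\Z)$. Choose a based homotopy $H_t$ from $s$ to $s'$ in $Y^\circ$ that is transverse to $D$ as a map on $S^2\times[0,1]$. We may assume that the function $t$ has non-degenerate critical points on the curve $H^{-1}(D)$, at distinct times. At each critical time, two intersection points of opposite signs are born or die. There are no negative points at the two ends. So the negative points trace out finitely many arcs, each running from a birth to a death.

Along one such arc, let $\delta_t$ be the restriction of $H_t$ to a small disc around the negative point. Choose a replacement $F_t$ just after the birth. Carry it along the arc by attaching the annulus in $O$ swept out by the boundary of $\delta_t$. The spheres $v_t=F_t\cup(-\delta_t)$ then vary by a positive homotopy. Joining them to the base point, we obtain a single $\pi$-orbit in $\cS$. Let $v_a$ represent this orbit, where $a$ indexes the arc.

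Let $s_t$ be obtained from $H_t$ by making these replacements along all arcs. It is a based positive sphere, and it varies by a positive homotopy between critical times.

Near a birth, the change takes place in a small disc $\Delta$ of the domain, which $H_t$ maps into a ball $B$ with $(B,B\cap D)\cong(\C^d,\C^{d-1})$. Before the birth, $s_t|_\Delta$ lies in $O$. After it, $s_t|_\Delta$ consists of $F_t$ and an annulus in $B$ with one positive point. So the class of $s_t$ changes by adding the sphere formed from these two versions of $s_t|_\Delta$. This sphere is the union of $F_t$ and a positive disc in $B$ with one intersection point.

Such a disc in $B$ is determined by its boundary, up to positive homotopy fixing the boundary. Indeed, one can move the zero of its first coordinate and normalize the germ there; the remaining ambiguity is a winding number across an annulus, which is removed by rotating the germ. So the added sphere is $g_a\cdot v_a$ for some $g_a\in\pi$.

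In the same way, at the death of the arc the class of $s_t$ loses a summand $g'_a\cdot v_a$. Combining all critical times, we obtain
\[
s+\sum_ag_a\cdot v_a=s'+\sum_ag'_a\cdot v_a\quad\text{in }\cS .
\]
After adding $u$ to both sides, we may drop the $g_a$ and $g_a'$ by Proposition \ref{prop:u}(3). We conclude with Proposition \ref{prop:u}(1).
\end{proof}

\begin{theorem}\label{thm:top}
There is an integer $N\geq1$ such that every class $\beta$ with $\beta\cdot D_i\geq N$ for all $i$ is represented by exactly one full element of $\cS$.
\end{theorem}

\begin{proof}
Choose $N\geq1$ with $N\geq j_0n_i(u)+m|R|$ for all $i$. Write $\beta=[s]-j[u]$ with $s$ full. Then $n_i(s)\geq jn_i(u)+m|R|$. By Proposition \ref{prop:u}(2), $s=ju+s'$, where $s'$ is full and of class $\beta$.

Suppose that $s_1$ and $s_2$ are full and of class $\beta$. By the same proposition, $s_l=j_0u+a_l$ for $l=1,2$. Since $[a_1]=[a_2]$, Proposition \ref{prop:stable} gives $a_1+ju=a_2+ju$ for some $j$. By the choice of $j_0$, we get $s_1=s_2$.
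\end{proof}

\begin{corollary}\label{cor:unique}
A class with $\beta\cdot D_i\geq N$ for all $i$ carries at most one Manin component.
\end{corollary}

\begin{proof}
Transverse members of Manin components are full by Proposition \ref{prop:manin}. Any two of class $\beta$ are positively homotopic by Theorem \ref{thm:top}. They lie in the same component by Theorem \ref{thm:filling}.
\end{proof}

\subsection{Connected stabilizers}

For $I\subset\{1,\dots,k\}$, put $Y_I=O\cup\bigcup_{i\in I}D_i^\circ$. A transverse curve of class $\beta$ lies in $Y_I$ for $I=\{i\mid\beta\cdot D_i>0\}$.

\begin{theorem}\label{thm:connected}
Suppose that $C$ is connected. Two transverse curves of class $\beta$ lie in the same component if and only if they are homologous in $Y_I$. In particular, $\beta$ carries at most one dominant component if $\beta\cdot D_i>0$ for all $i$. The same conclusion holds for every $\beta$ if $\pi_2(O)=0$.
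\end{theorem}

\begin{proof}
The condition is clearly necessary. Conversely, let $s,s'\in\cS$ represent the two curves. Since $\Gamma=1$, each $R_i$ is a single point and $\cM$ is commutative. So $s$ and $s'$ have the same image in $\cM$, and $s'=s+a$ with $a\in\pi_2(O)$. By Theorem \ref{thm:filling}, this settles the case $\pi_2(O)=0$.

In general, assume that $a$ vanishes in $H_2(Y_I,\Z)$. By the Gysin sequence, its class in $H_2(O,\Z)$ is a sum of tori $T(\gamma)$. Here $\gamma$ is a loop in $D_i^\circ$ with $i\in I$, and $T(\gamma)$ is the normal circle bundle over $\gamma$.

The Borel construction $O_G=EG\times_GO$ is the simply connected space $BC$. By \eqref{eq:les}, the map $\pi_2(O)\to H_2(O_G,\Z)=\pi_1(C)$ is injective. The elements $a'\in\pi_2(O)$ with $s+a'=s$ form a subgroup. It therefore suffices to find, for each $\gamma$, an element of this subgroup with the same image as $T(\gamma)$ in $H_2(O_G,\Z)$.

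Since $i\in I$, the sphere $s$ meets $D_i^\circ$. We base $\gamma$ at an intersection point and choose a loop $\delta_t$ of small positive discs along $\gamma$, with $\delta_0$ a part of $s$. A marked boundary point of $\delta_t$ traces out a loop in $O$. The map $\pi_1(G)\to\pi$ is onto. So after replacing $\delta_t$ by $g_t\cdot\delta_t$, for a suitable loop $g_t$ in $G$, this loop is null-homotopic. The replacement does not change the class of the boundary torus in $O_G$.

Now drag $\delta_0$ around the loop, inserting the annulus swept out by its boundary. This is a positive homotopy from $s$ to a sphere that differs from $s$ by the inserted annulus. As the marked point traces a null-homotopic loop, the result is $s+a'$, where $a'\in\pi_2(O)$ is homologous to the boundary torus. This is the required element.
\end{proof}

\section{Existence of Manin components}\label{sec:existence}

Theorem \ref{thm:top} and the filling-in procedure give pairs $(A,s)$ in every class with $\beta\cdot D_i\geq N$. Their bundles need not deform to trivial ones. For example, let $\mathrm{SL}_2$ act diagonally on $\PP^1\times\PP^1$. The class $(-1,n)$ contains positive spheres for $n\geq1$, but no holomorphic curve. We now show that, for nef classes, this failure is bounded.

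\subsection{The bundle of a general pair}

\begin{proposition}\label{prop:bounded}
There is an integer $b\geq0$, depending only on $G$, with the following property. Every nef class $\beta$ with $\beta\cdot D_i\geq N$ for all $i$ is represented by a pair $(A,s)\in\cP$ such that $s$ is full and $T_s$ is a sum of line bundles of degree at least $-b$.
\end{proposition}

\begin{proof}
By Theorems \ref{thm:top} and \ref{thm:filling}, there is a non-empty open set in $\cP$ on which $s$ is a full positive sphere of class $\beta$. Let $\bar G$ be the adjoint group of the quotient of $G$ by its radical. By semicontinuity, this open set contains a ball $\mathcal U$ on which the splitting type of the adjoint bundle of $E_A\times_G\bar G$ is constant. By Grothendieck's theorem \cite{Gro}, this $\bar G$-bundle is given by a dominant cocharacter $\mu$, so that a root $\lambda$ contributes the summand $\cO(\langle\lambda,\mu\rangle)$. We claim that
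\begin{equation}\label{eq:claim}
\langle\lambda,\mu\rangle\leq1\quad\text{for every simple root }\lambda .
\end{equation}

Suppose that this fails for $\lambda$. Let $P\subset G$ be the preimage of the maximal parabolic subgroup associated to $\lambda$. The Harder--Narasimhan filtration gives a reduction of $E_A$ to $P$, which varies holomorphically over $\mathcal U$. The bundle
\[
Q=\g_A/\p_A
\]
is a non-zero sum of line bundles of degree at most $-2$. We will construct an effective divisor on which $\beta$ is negative.

\emph{Step 1: the map $\g_A\to Q$ factors through $T_s$.} Since the reduction varies holomorphically, the class in $H^1(\g_A)$ of any tangent vector to $\mathcal U$ comes from $H^1(\p_A)$. By Lemma \ref{lem:smooth}(1),
\[
\ker\bigl(H^1(\g_A)\to H^1(T_s)\bigr)\subset\ker\bigl(H^1(\g_A)\to H^1(Q)\bigr).
\]
Both $Q^*$ and $T_s^*$ are subsheaves of $\g_A^*$. By Serre duality, the inclusion above says that
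\[
H^0(Q^*\otimes K)\subset H^0(T_s^*\otimes K).
\]
The bundle $Q^*\otimes K$ is globally generated, so $Q^*\subset T_s^*$. Dually, $\g_A\to Q$ factors through a holomorphic map $q:T_s\to Q$.

We now work in local holomorphic trivializations of the $P$-bundle. At points where $s$ lies in $O$, the factorization shows that the stabilizer of $s$ in $\g$ is contained in $\p$, and that $\ker q=\p\cdot s$.

\emph{Step 2: the section stays in one $P$-orbit.} Consider a holomorphic disc in $\mathcal U$ with coordinate $t$. A change of trivialization alters $ds$ by elements of $\p\cdot s$, which $q$ annihilates. So for each $t$, the expressions
\[
q(\partial_zs)\,dz\qquad\text{and}\qquad q(\partial_ts)
\]
are global holomorphic sections of $Q\otimes K$ and $Q$ on $\PP^1$. Both vanish, since $Q$ is negative.

Thus $ds$ takes values in $\p\cdot s$ wherever $s$ lies in $O$. This space has the constant dimension $\dim P-\dim C$. Along any path we can therefore lift the derivative of $s$ to $\p$ and integrate it. It follows that, for all pairs in $\mathcal U$, the values of $s$ in $O$ lie in one and the same $P$-orbit. After conjugating $P$, we may assume that this orbit is $P\cdot o$.

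By Step 1, $P$ contains the identity component of $C$. Over $s^{-1}(O)$, the section $s$ reduces the structure group of $E_A$ to $C\cap P$. Hence $\Gamma_s$ lies in the image of $C\cap P$ in $\Gamma$. Since $s$ is full, we conclude that $C\subset P$.

\emph{Step 3: a negative divisor.} The projection $O=G/C\to G/P$ defines an equivariant rational map $\psi$ from $Y$ to $G/P$. Its indeterminacy locus has codimension at least two. Let $\Lambda$ be the line bundle on $Y$ that extends the pull-back of the anticanonical bundle of $G/P$. It has a non-zero section.

The map $\psi$ is the same for all pairs in $\mathcal U$. By Lemma \ref{lem:smooth}(2), we can choose one for which $s$ avoids the indeterminacy locus. By Step 2, $\psi\circ s$ is the section of $E_A/P$ given by the reduction to $P$. The vertical tangent bundle along this section is $Q$. As $E_A$ is smoothly trivial, we get
\[
\beta\cdot\Lambda=\deg Q<0 .
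\]
This contradicts the nefness of $\beta$ and proves \eqref{eq:claim}.

All characters of $G$ have degree zero on $E_A$. Together with \eqref{eq:claim}, this leaves finitely many possibilities for the bundle induced on the quotient of $G$ by its unipotent radical. The module $\g$ has a filtration whose graded pieces are modules over this quotient. So the summands of $\g_A$ have degree at least $-b$, with $b$ depending only on $G$. Since $\g_A\to T_s$ is generically surjective, the same bound holds for $T_s$.
\end{proof}

\subsection{The geometric Manin conjecture}

\begin{theorem}\label{thm:main}
There is a class $\beta_0$ such that the following hold whenever $\beta\in H_2(Y,\Z)$ and $\beta-\beta_0$ is nef.
\begin{enumerate}
\item There is exactly one Manin component of class $\beta$. Its general member does not lift to any given generically finite cover of degree greater than one.
\item The general member of every other dominant component of class $\beta$ lifts to the normalization of $Y$ in $G/C'$, for some proper subgroup $C'\subset C$ of finite index.
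\item The numerical class of $\beta$ carries exactly $|\Br(Y)|$ Manin components.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $Y$ is rationally connected, it contains an immersed very free rational curve \cite[IV.3.9 and II.3.14]{Kollar}. Let $\eta$ be its class, which is nef. Its deformations and their $G$-translates pass through every point of $O$ with general tangent direction. Let $h$ be the class of a complete intersection of $d-1$ very ample divisors, and put
\[
\beta_0=Nh+db\,\eta .
\]
If $\beta-\beta_0$ is nef, then $\beta$ is positive on all non-zero effective divisors, and $\beta\cdot D_i\geq N$ for all $i$. Corollary \ref{cor:unique} gives uniqueness in (1). Proposition \ref{prop:manin} and its proof give the statements about lifts in (1) and (2).

For existence, apply Proposition \ref{prop:bounded} to the class $\beta-db\,\eta$. We obtain a section $s$ of the smooth projective fibration $E_A\times_GY\to\PP^1$, with normal bundle $T_s$. Attach $db$ curves of class $\eta$ as in Lemma \ref{lem:comb}, at points of $s^{-1}(O)$. Smoothing the comb gives a pair $(A,s')\in\cP$ of class $\beta$ with $H^1(T_{s'})=0$. Outside small discs around the attaching points, $s'$ is close to $s$. The loops witnessing the fullness of $s$ can be chosen to avoid these discs, so $s'$ is full.

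By Lemma \ref{lem:smooth}(1), the projection $\cP\to\mathcal A$ is a submersion at $(A,s')$. By Lemma \ref{lem:theta}, there is a nearby pair whose bundle is trivial. A gauge transformation turns it into a full holomorphic curve of class $\beta$. Nearby transverse curves are full as well. So this curve lies in a Manin component, by Proposition \ref{prop:manin}.

Finally, $H^1(Y,\cO)=H^2(Y,\cO)=0$. Hence $\mathrm{Pic}(Y)=H^2(Y,\Z)$, and $\Br(Y)$ is the torsion subgroup of $H^3(Y,\Z)$. The latter has the same order as the torsion subgroup of $H_2(Y,\Z)$. So each numerical class consists of $|\Br(Y)|$ homology classes, and (3) follows from (1).
\end{proof}

\begin{example}
Let $C\subset\mathrm{SL}_n(\C)$ be finite, and let $Y$ be a smooth projective equivariant compactification of $\mathrm{SL}_n(\C)/C$. Then $\Br(Y)$ is the Bogomolov multiplier of $C$, which is non-zero for suitable $p$-groups \cite{Bog}. For these varieties, every sufficiently positive numerical class carries several Manin components. They are distinguished by torsion in $H_2(Y,\Z)$.
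\end{example}

\end{document}
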